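\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\kob}{kob}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qb}{\breve{\mathbb Q}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\HH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
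\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Xt}{\widetilde X}

\title{Rigidity of Rapoport--Zink spaces and local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a basic local Shimura variety whose group $J$ has no anisotropic factor determines its adjoint local Shimura datum. More precisely, every finite \'etale correspondence with another local Shimura variety, or between quotients by discrete groups, factors through a Hecke correspondence. For such data, the exceptional isomorphisms of Rapoport--Zink spaces are therefore exactly those which come from isomorphisms of adjoint groups. The proof rests on a Liouville theorem, which we deduce from the existence of projective curves in the image of the Hodge--Tate period map.
\end{abstract}

\maketitle

\section{Introduction}

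Let $(G,b,\mu)$ be a local Shimura datum over $\Qp$, and let $J$ be the $\sigma$-centralizer of $b$. To each open compact subgroup $K\subset G(\Qp)$ there corresponds a smooth rigid space $\M_K$, the local Shimura variety of level $K$, cf.\ \cite{SW}. The limit $\M_\infty$ of this tower carries an action of $G(\Qp)\times J(\Qp)$. When $K$ is parahoric and the datum is of EL or PEL type, $\M_K$ is the generic fiber of a formal moduli space of $p$-divisible groups \cite{RZ}. The basic example is Drinfeld's half-space.

Different moduli problems can have the same solution. Kudla and Rapoport \cite{KR} proved that the formal model of the Drinfeld half-plane is also a Rapoport--Zink space for a unitary group in two variables. They attributed this to the accidental isomorphism ${\rm PU}_2\simeq{\rm PGL}_2$, and asked for other exceptional isomorphisms between Rapoport--Zink spaces. Further ones were found or conjectured in \cite{Ki,RZ2,KRZ}. Scholze and Weinstein \cite[Lecture 25]{SW} and Pappas and Rapoport \cite{PR} then gave a general mechanism: the connected components of these formal schemes depend only on the adjoint datum and the parahoric.

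In this paper we prove the converse. Some hypothesis is necessary, since the Lubin--Tate space of height $n$ is an open ball whatever the ground field. The hypothesis we need is the analogue of the absence of compact factors in the theory of symmetric spaces.

We call a datum \emph{reduced} if $G\neq1$ is adjoint and $\mu$ is non-trivial on each $\Qp$-simple factor. Any datum of positive dimension has an associated reduced datum, obtained by passing to $G_{\rm ad}$ and deleting the factors on which $\mu$ is trivial. A connected component of the original local Shimura variety is finite \'etale over one for the reduced datum, because $G\to G_{\rm ad}\times G_{\rm ab}$ is a central isogeny and the discarded groups give spaces of dimension zero. So we consider reduced data only. We call a reduced datum \emph{isotropic} if
\begin{center}
$b$ is basic and every $\Qp$-simple factor of $J$ is isotropic.
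\end{center}
An anisotropic simple adjoint group over $\Qp$ is the Weil restriction of ${\rm PGL}_1$ of a division algebra. Hence the condition holds for the Drinfeld spaces, for the basic unitary data in at least three variables, for the supersingular Siegel data of genus at least two, and for all basic data without factors of type $A$, including those of type $E_6$ and $E_7$.

An \emph{isomorphism} $\psi:(G,b,\mu)\to(G',b',\mu')$ is a pair $(\alpha,j)$, where $\alpha:G\to G'$ is an isomorphism over $\Qp$ with $\alpha(\mu)$ conjugate to $\mu'$, and where $j\in G'(\Qb)$ satisfies $b'=j\,\alpha(b)\,\sigma(j)^{-1}$. It induces isomorphisms $G\to G'$, $J\to J'$ and $\M_\infty\to\M'_\infty$, all denoted by $\psi$. The automorphisms with $\alpha$ inner give the action of $G(\Qp)\times J(\Qp)$.

Fix a finite extension $E$ of $\Qb$ containing the reflex fields, and regard all spaces as spaces over $E$. The group $J(\Qp)$ acts properly on $\M_K$. Hence a discrete torsion-free subgroup $\Gamma\subset J(\Qp)$, possibly trivial, has a quotient $S=\Gamma\backslash\M_K$, and $\M_K\to S$ is a topological covering. Let $S'=\Gamma'\backslash\M'_{K'}$ be a second space of this kind. An isomorphism $\psi$ of the two data defines a \emph{Hecke correspondence}
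\[
S_\psi=(\Gamma\cap\psi^{-1}\Gamma')\backslash\M_{K\cap\psi^{-1}K'}\longrightarrow S\times S'.
\]
Our main theorem is as follows.

\begin{thm}\label{main}
Let $(G,b,\mu)$ be isotropic, and let $(G',b',\mu')$ be any reduced datum. Let $X$ be a connected rigid space over $E$ with an $E$-rational point, and let
\[
S\longleftarrow X\longrightarrow S'
\]
be finite \'etale morphisms. Then there is an isomorphism $\psi:(G,b,\mu)\to(G',b',\mu')$ such that $X\to S\times S'$ factors through $S_\psi$.
\end{thm}

There is no restriction on $p$, on the ramification of $G$, or on the levels. The rational point can always be arranged by enlarging $E$ and passing to a component.

Let $C$ be the completed algebraic closure of $E$. We call an isomorphism $\M^0\to\M'^0$ between geometrically connected components of $\M_K$ and $\M'_{K'}$ \emph{modular} if there is an isomorphism $\psi$ of data which lifts it on some connected component of $\M_{\infty,C}$ above $\M^0$.

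\begin{coro}\label{mostow}
Let $(G,b,\mu)$ be isotropic, and let $\M^0\subset\M_K$ be a connected component with an $E$-rational point. Let $\Gamma^0\subset\Gamma$ and $J^0\subset J(\Qp)$ be its stabilizers.
\begin{enumerate}
\item[(i)] Every isomorphism of $\Gamma^0\backslash\M^0$ with a connected component of $S'$ lifts to a modular isomorphism of $\M^0$ with a component of $\M'_{K'}$, which conjugates $\Gamma^0$ onto the stabilizer of that component in $\Gamma'$.
\item[(ii)] Every automorphism of $\M^0$ over $E$ is modular, and the image of $J^0$ has finite index in $\Aut_E(\M^0)$.
\end{enumerate}
\end{coro}

By a \emph{Rapoport--Zink space} we mean the base change to $O_E$ of a normal flat formal scheme representing the integral local Shimura variety of a datum and a parahoric subgroup. It exists, for instance, for all data of abelian type when $p\ne2$, cf.\ \cite{PR}. The parahoric determines a facet in the building of the group of the associated reduced datum.

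\begin{coro}\label{RZ}
Let $\N$ and $\N'$ be Rapoport--Zink spaces of positive relative dimension, and assume that the reduced datum of $\N$ is isotropic. Then $\N$ and $\N'$ have isomorphic connected components if and only if there is an isomorphism of their reduced data which matches the two facets.
\end{coro}

The ``if'' part is the theorem of Pappas and Rapoport. The ``only if'' part answers the question of \cite{KR} in the isotropic case: there are no other exceptional isomorphisms.

The earlier rigidity results known to us concern Drinfeld spaces. Berkovich \cite{B} proved that the automorphism group of the Drinfeld half-space is the projective linear group, and deduced Mustafin's conjecture that isomorphic quotients come from conjugate discrete groups. Alon \cite{A} determined the automorphisms of products and corrected a point in Berkovich's argument. These proofs use the intrinsic retraction onto the Bruhat--Tits building, and the constancy of bounded functions. We make no use of such a retraction, but we do prove the constancy of bounded functions for every isotropic datum (Theorem \ref{liouville}). The reason for it is that the isotropy of $J$ forces the complement of the image of the Hodge--Tate period map to have codimension at least two, so that this image contains many projective curves.

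The rest of the proof follows the pattern of the rigidity theorems of Mok \cite{Mok} and of Simpson's uniformizing Higgs bundles \cite{Si}. We show that the Hodge--Tate norm on the tangent bundle is equivalent to the Kobayashi metric, and hence is intrinsic up to a constant. A vanishing theorem for bounded tensors then compares the two structure groups of the tangent bundle. By the work of Pan \cite{Pan}, extended by Dospinescu and Rodr\'\i guez Camargo \cite{DRC}, the structure group and the Faltings extension govern the local system after tensoring with $\Oh$. Finally, the Liouville theorem removes $\Oh$. It plays the role which Scholze's primitive comparison theorem \cite{S1} plays for proper spaces.

\medskip

{\bf Notation.} The letter $D$ denotes a complete algebraically closed extension of $C$, and $\xi$ a generator of the maximal ideal of $B^+_\dR$. Topological terms refer to the Berkovich spaces of rank one points, and $\HH(x)$ is the completed residue field of $x$. We write $\Oh$ for the completed structure sheaf and $T$ for the tangent bundle. A map is \emph{profinite \'etale} if it is a cofiltered limit of finite \'etale maps. Primed symbols refer to the second datum.

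\section{The Hodge--Tate period map}\label{sec2}

In this section and the next, we take $E$ so large that $G_E$ is split and $\mu$ is defined over $E$. Write $G_E=G_1\times G_0$, where $G_1$ is the product of the simple factors on which $\mu$ is non-trivial. Since the datum is reduced, the Galois conjugates of $\fg_1=\Lie G_1$ span $\fg=\Lie G$.

Let $\fg_1=\fn\oplus\mathfrak l\oplus\fn^-$ be the decomposition into the weight spaces $1,0,-1$ of $\mu$. Let $P$, $P^-$ and $L$ be the connected subgroups of $G_1$ with Lie algebras $\mathfrak l\oplus\fn$, $\mathfrak l\oplus\fn^-$ and $\mathfrak l$. Put $\F=G_1/P$ and $d=\dim\F$. We also write $\mu\in\mathfrak l$ for the derivative of $\mu$, and put
\[
\fa=\fn\oplus E\mu .
\]
As $G_1$ is adjoint, $L$ acts faithfully on $\fn$, and it contains the scalars. The adjoint action identifies $P$ with the group of all automorphisms of $\fa$ which preserve $\fn$, act on $\fn$ through $L$, and act trivially on $\fa/\fn$. For $y=gP$, put $\fn_y=\Ad(g)\fn$ and $\fa_y=\Ad(g)\fa$.

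A point $x\in\M_\infty(D)$ is a modification $\E_b\dashrightarrow\E_1$ of $G$-bundles on the Fargues--Fontaine curve. It is determined by its expansion at the point of modification, which, with a suitable sign convention for $\mu$, has the form
\begin{equation}\label{gamma}
\gamma_x=g\,\mu(\xi)^{-1}h,\qquad g,h\in G(B^+_\dR(D)).
\end{equation}
With a bar denoting the image in $G_1(D)$, the two period maps are $\pi_\dR(x)=\bar h^{-1}P^-$ and $\pi(x)=\bar gP$. We use the following facts, cf.\ \cite[Lectures 23, 24]{SW}, \cite[\S\S6--8]{S1}, \cite{LZ}, \cite{DRC}.

\smallskip

\noindent(A) The map $\pi_\dR$ descends to an \'etale map $\M_K\to G_1/P^-$. It identifies $\M_K$ with the space of $K$-level structures on the modifications of $\E_b$ parametrized by $G_1/P^-$. If $b$ is basic, then $\pi$ is a $J(\Qp)$-torsor over an open subset $\F^a\subset\F$.

\smallskip

\noindent(B) The local system on $\M_K$ attached to $\fg$ is de Rham. The associated connection is the trivial one on $\fg\otimes\OO$, with the filtration given by $\pi_\dR$, and the comparison isomorphism at $x$ is $\Ad(\gamma_x)$. At classical points the local system is crystalline, with isocrystal $(\fg\otimes\Qb,\Ad(b)\sigma)$.

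\smallskip

\noindent(C) Through $\pi_\dR$, the bundle $T$ has an $L$-structure, whose frames at $x$ are the maps $\Ad(\bar h^{-1}):\fn\to T_x$. We call them \emph{$L$-frames}. The comparison isomorphism gives
\begin{equation}\label{KS}
T_x(1)\simeq\fn_{\pi(x)}\subset\fg\otimes D ,
\end{equation}
under which $\Ad(\bar h^{-1})$ corresponds to $\Ad(\bar g)$. In particular, if $W$ is a representation of $L$ on which the cocharacter $\mu$ acts trivially, the associated analytic vector bundle becomes $\pi^*(G_1\times^PW)$ on $\M_\infty$.

\smallskip

\noindent(D) A $\mathbb Z_p$-local system $\mathbb L$ on a smooth rigid space over $C$ has a geometric Sen operator $\theta$, which makes $T(1)$ act on $\mathbb L\otimes\Oh$. It is functorial in $\mathbb L$ and in the space \cite{RC}. For the local system attached to a representation of $G$, the operator $\theta(v)$ is, up to a universal sign, the action of the element of $\fn_{\pi(x)}$ given by \eqref{KS}, cf.\ \cite{DRC}.

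\smallskip

For a smooth rigid space $X$ over $E$, tensor the Faltings extension of $\Omega^1_X\otimes\Oh$ by $\Oh(1)$ with $T$, and pull back along ${\rm id}\in T\otimes\Omega^1_X$. This gives an extension
\[
0\longrightarrow T\otimes\Oh(1)\longrightarrow\A\longrightarrow\Oh\longrightarrow0,
\]
which depends only on $X$ and is compatible with \'etale maps.

\smallskip

\noindent(E) On $\M_\infty$, the extension $\A$ is equivariantly isomorphic, up to a universal sign, to the extension with fibers $\fn_{\pi(x)}\subset\fa_{\pi(x)}$.

\smallskip

This is the identification of \cite{Pan,DRC}, and we recall the reason. By (B), $\fg\otimes\Oh$ is the kernel of the total Higgs field on $\bigoplus_i{\rm gr}^i(\fg\otimes\OO)\otimes\OO\mathbb C(-i)$, where $\OO\mathbb C={\rm gr}^0\OO\mathbb B_\dR$. The graded bundle contains the Higgs subbundle $T\oplus\OO\mu$, with Higgs field $\mu\mapsto\pm{\rm id}_T$. The kernel for this subbundle has fibers $\fa_{\pi(x)}$. It is also $\A$, because the part of $\OO\mathbb C$ of degree at most one is the Faltings extension twisted by $(-1)$.

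Fix a $K$-stable $\mathbb Z_p$-lattice in $\fg$. By \eqref{KS} and (E), it defines norms $|\ |$ on the fibers of $T$ and of $\A$. They are invariant under $J(\Qp)$ and under Galois groups. Fix also a finite cover of $\F$ by open affinoids $\F_i$ with sections $g_i:\F_i\to G_1$. We call the maps $\Ad(g_i(\pi(x))):\fa\otimes D\to\A_x$ \emph{standard frames}. They and their inverses are uniformly bounded. The norms and the $L$-structure descend to $S$, and we pull them back to any space \'etale over $S$.

The following two propositions are proved in section \ref{sec5}.

\begin{prop}\label{curves}
Assume that the datum is isotropic.
\begin{enumerate}
\item[(i)] For any morphism $\ell:\PP^1_C\to\F_C$, the set of $g\in G_1(C)$ such that $g\ell$ factors through $\F^a$ is open and non-empty.
\item[(ii)] After enlarging $D$, any two points of $\F^a(D)$ lie in the image of a morphism from a smooth connected projective curve to $\F^a_D$. In particular, $\F^a_C$ is connected.
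\end{enumerate}
\end{prop}

Let $\mathbb D$ be the closed unit disc over $C$. For $x\in X(C)$ and $v\in T_x$, let $\kob_X(v)$ be the infimum of $|\lambda|$ over all $\lambda\in C$ and all $f:\mathbb D\to X_C$ with $f(0)=x$ and $\lambda f'(0)=v$.

\begin{prop}\label{kob}
Let the datum be any reduced datum, and let $X$ be connected and finite \'etale over $S$. There is a constant $c$ such that $c^{-1}|v|\le\kob_X(v)\le c|v|$ for all $x\in X(C)$ and $v\in T_x$.
\end{prop}

\section{A Liouville theorem}\label{sec3}

In this section the datum is isotropic. Let $X$ be connected and finite \'etale over $S$. Let $\Pi$ be a profinite group with a continuous homomorphism to $K$, and let $\Xt\to X$ be a pro-\'etale $\Pi$-torsor with an equivariant map to $\Gamma\backslash\M_\infty$ over $S$. We write $\pi:\Xt\to\F^a$ for the induced map. A function on $\Xt$ is called \emph{tempered} if it is bounded above each compact subset of $\F^a$.

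\begin{thm}\label{liouville}
Let $W$ be a continuous representation of $\Pi$ on a finite-dimensional $E$-vector space. Every tempered $\Pi$-equivariant element $s\in W\otimes_E\Oh(\Xt)$ is constant on each connected component of $\Xt_C$. In particular, every bounded analytic function on $X$ is locally constant.
\end{thm}

We first need some potential theory. Call $Y\to Z$ a \emph{covering} of the rigid space $Z$ if each point of $Z$ has a connected affinoid neighbourhood $U$ such that $Y_U$ is a disjoint union of profinite \'etale $U$-spaces. Coverings are stable under base change. An open and closed subset of a covering is a covering, and a non-empty covering of a connected space is surjective.

A $\Qp$-local system has a lattice near each point \cite[\S8.4]{KL}. Hence the torsor $\M_\infty\to\F^a$ reduces locally to an open compact subgroup of $J(\Qp)$. Such a subgroup meets every conjugate of $\Gamma$ trivially. It follows that $\Xt_C$, and each of its connected components, is a covering of $\F^a_C$. By Proposition \ref{curves}(ii), each component surjects onto $\F^a_C$.

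\begin{lemma}\label{pot}
Let $Y\to Z$ be a covering, and let $f\in\Oh(Y)$.
\begin{enumerate}
\item[(i)] If $Z$ is a smooth connected affinoid and $Y$ is non-empty and profinite \'etale over $Z$, then $|f|$ attains its maximum above a point of the Shilov boundary of $Z$.
\end{enumerate}
Now let $Z$ be a smooth connected projective curve over $D$, and let $f$ be bounded.
\begin{enumerate}
\item[(ii)] For each non-empty open $V\subset Z$, we have $\sup_Y|f|=\sup_{Y_V}|f|$.
\item[(iii)] If $|f|\le1$, then the set $\{|f|<1\}$ is empty or surjects onto $Z$.
\item[(iv)] If $Z=\PP^1$ and $m>0$, then every bounded section of $\OO(-m)$ on $Y$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0\to U$ be a non-empty profinite \'etale piece of $Y$. Fix $\epsilon>0$ and $z\in U$. Germs of functions on finite \'etale covers are dense in the residue fields of $Y_0$, and the fiber above $z$ is compact. So, after shrinking $U$ around $z$, there are a finite \'etale $U'\to U$, a surjection $Y_0\to U'$ over $U$, and $g\in\OO(U')$ with $|f-g|<\epsilon$. If $t^n+\sum a_it^{n-i}$ is the characteristic polynomial of $g$, then
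\[
u(z):=\log\max\Big(\epsilon,\ \max_{Y_0\ni x\mapsto z}|f(x)|\Big)=\log\max\Big(\epsilon,\ \max_i|a_i(z)|^{1/i}\Big).
\]
Thus $u$ is continuous. If $U$ is a smooth curve, $u$ is piecewise affine and subharmonic in the interior: the sum of its outgoing slopes at each point is non-negative, cf.\ \cite{Th}, \cite{BPR}.

For curves, (i) now follows from the maximum principle. In general, choose a finite surjection from $Z$ to a closed polydisc. It is flat, and the Shilov boundary is the fiber above the Gauss point. Given $x\in Y(D)$, enlarge $D$ and draw a disc $t\mapsto x_0+tw$ through the image $x_0$ of $x$, where the residues of the coordinates of $w$ are algebraically independent over the old residue field. The Gauss point of this disc maps to that of the polydisc. Apply the case of curves to the normalization of the inverse image of the disc.

(ii) Choose a semistable vertex set $\Sigma\subset Z$ without loops, with at least two points, and with a point in $V$. The closed star of $v\in\Sigma$ consists of $v$, the adjacent open discs and annuli, and the neighbouring vertices. After refining $\Sigma$, each closed star lies in the interior of an affinoid $U$ as in the definition of a covering. For each piece $Y_0$ above $U$, the function $u$ is convex along the edges and does not increase along paths entering the discs. Hence
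\[
u(v)\le\sum_{w}\lambda_{vw}\,u(w),
\]
where $w$ runs over the neighbours of $v$, and the weights $\lambda_{vw}>0$ have sum $1$ and are inversely proportional to the lengths of the edges. This inequality passes to the supremum over all pieces, which is a bounded function $u_Y$ on $Z$. As the graph is finite and connected, $u_Y$ is constant on $\Sigma$. On each disc or annulus, $u_Y$ is bounded by its values at the adjacent vertices. So its supremum is attained at the chosen point of $V$. Now let $\epsilon\to0$.

(iii) The set is open. Suppose $|f(x)|=1$, and take $g$ as above with $\epsilon<1$. Then $|g|\le1$, with equality at an interior point of $U'$. By the maximum principle $|g|=1$ near that point, so $|f|=1$ near $x$. Thus $\{|f|<1\}$ is also closed, and is a covering of $Z$.

(iv) Let $s$ be such a section, and let $t\ne0$ be a section of $\OO(m)$ on $\PP^1$. The function $st$ is bounded, and is arbitrarily small above small discs around a zero of $t$. By (ii), $st=0$. Since this holds for all $t$, we get $s=0$.
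\end{proof}

Let $Y$ be a connected component of $\Xt_C$, and let $A\subset\M_K$ be a non-empty connected open affinoid. For $j\in J(\Qp)$, let $Y_j$ be the pull-back of $Y$ along the map $A\xrightarrow{j}\M_K\to S$. It is profinite \'etale over $A$.

\begin{lemma}\label{sup}
A tempered function $f$ on $Y$ is bounded. Its supremum is equal to the supremum of $|f(x)|$ over all $j$ and all points $x\in Y_j$ above the Shilov boundary of $A$.
\end{lemma}

\begin{proof}
Let $A_\infty\subset\M_\infty$ be the inverse image of $A$. The set $\pi(A_\infty)$ is compact and contains a non-empty open set $V$. Every point of $Y$ above $V$ comes from some $Y_j$. Given $x\in Y(D)$, join $\pi(x)$ to a point of $V(C)$ by a projective curve in $\F^a$. Lemma \ref{pot}(ii) gives $|f(x)|\le\sup_{Y_V}|f|<\infty$. Now apply Lemma \ref{pot}(i) to each $Y_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
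Choose a basis of a $\Pi$-stable lattice in $W$. By Lemma \ref{sup}, the coordinates of $s$ are bounded on $Y$, say by $R$. Suppose that a coordinate $f$ is not constant on $Y$. Fix $x_0\in Y(C)$ and put $a=\sup_Y|f-f(x_0)|>0$. Choose $c\in C$, algebraic over $E$, with $|f(x_0)-c|<a$. Then $\sup_Y|f-c|=a$.

We claim that this supremum is attained. Choose $m$ with $|p^m|R\le|p^3|a$, and let $\Pi_m\subset\Pi$ be the open subgroup acting trivially on the lattice modulo $p^m$. Let $x\in Y_j$ lie above a Shilov point $\eta$ of $A$, and regard it as a point with values in the completed algebraic closure of $\HH(\eta)$. Its image in $\Xt/\Pi_m$ is defined over an extension $H$ of $\HH(\eta)$ whose degree is bounded independently of $j$ and $x$. Since $s$ is equivariant and defined over $E$,
\[
|\tau f(x)-f(x)|\le|p^3|a\qquad\text{for all }\tau\in\Gal(\bar H/H).
\]
By Ax's theorem \cite{Ax}, whose constant is $|p|^{-p/(p-1)^2}\le|p|^{-2}$, the element $f(x)$ is at distance at most $|p|a$ from $H$. So $|f(x)-c|$ is either at most $|p|a$, or lies in the value group of $H(c)$. There are finitely many $\eta$, and the fields $\HH(\eta)$ are discretely valued. All these value groups therefore lie in one discrete subgroup of $|C^\times|$. The claim follows from Lemma \ref{sup}, and moreover $a=|\lambda|$ for some $\lambda\in C$.

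Put $g=(f-c)/\lambda$, so that $\max_Y|g|=1$ and $|g(x_0)|<1$. Let $x\in Y(D)$, and join $\pi(x)$ to $\pi(x_0)$ by a projective curve in $\F^a$. Lemma \ref{pot}(iii), applied to $g-g(x)$, gives a point $x'$ above $\pi(x_0)$ with $|g(x')-g(x)|<1$. The fiber of a covering above a $C$-point consists of $C$-points, so $g(x')\in O_C$. Thus $Y$ is the disjoint union of the open sets $\{|g-z|<1\}$, where $z$ runs over representatives of the residue field of $C$. As $Y$ is connected, only the one containing $x_0$ is non-empty. So $|g|<1$ everywhere, a contradiction.
\end{proof}

\section{Comparison of the two local systems}\label{sec4}

We now place ourselves in the situation of Theorem \ref{main}. Let
\[
\Xt=(\Gamma\backslash\M_\infty)\times_SX\times_{S'}(\Gamma'\backslash\M'_\infty),
\]
a torsor over $X$ under $K\times K'$, with period maps $\pi$ and $\pi'$. The word ``tempered'' always refers to $\pi$. The space $X_C$ is connected, since $X$ has a rational point. Fix a connected component $Y$ of $\Xt_C$. Let $\Delta\subset K\times K'$ be its stabilizer, i.e., the geometric monodromy group. The main step is the following.

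\begin{prop}\label{graph}
The Zariski closure of $\Delta$ in $G\times G'$ is the graph of an isomorphism $\alpha:G\to G'$.
\end{prop}

Let us first see how the theorem follows. An element of $K\times K'$ which stabilizes the connected component of $\Xt$ below $Y$ carries $Y$ to a Galois conjugate of $Y$. It therefore normalizes $\Delta$, and hence the graph of $\alpha$. The graph is its own normalizer, since $G$ is adjoint. So $\Xt$ contains a torsor $\Xt''$ under $K''=K\cap\alpha^{-1}K'$, embedded by $({\rm id},\alpha)$. In particular, $d\alpha$ defines an isomorphism between the $\Qp$-local systems of Lie algebras attached to $\fg$ and $\fg'$ on $X$.

Let $X^u$ be a connected component of $\M_K\times_SX\times_{S'}\M'_{K'}$. It is a topological Galois covering of $X$, with group $\Lambda\subset\Gamma\times\Gamma'$, and it has an $E$-rational point. By (B), the isomorphism of local systems induces a horizontal isomorphism $\fg\otimes\OO\to\fg'\otimes\OO$ on $X^u$, that is, an isomorphism of Lie algebras $\beta:\fg_E\to\fg'_E$. Applying $D_{\rm cris}$ at a rational point, we see that $\beta$ is defined over $\Qb$ and is an isomorphism of isocrystals. If a geometric point of $\Xt''\times_XX^u$ has images $x\in\M_\infty$ and $x'\in\M'_\infty$, then
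\[
\Ad(\gamma_{x'})\circ\beta=d\alpha\circ\Ad(\gamma_x).
\]
So the automorphism $\beta\circ d\alpha^{-1}$ of $\fg'\otimes\Qb$ is inner over $B_\dR$. As $G'$ is adjoint, it equals $\Ad(j)$ for a unique $j\in G'(\Qb)$, and
\begin{equation}\label{final}
\gamma_{x'}=\alpha(\gamma_x)\,j^{-1}.
\end{equation}
Compatibility with Frobenius gives $b'=j\alpha(b)\sigma(j)^{-1}$. By \eqref{gamma} and \eqref{final}, $\alpha(\mu)$ is conjugate to $\mu'$. Hence $\psi=(\alpha,j)$ is an isomorphism of data, and \eqref{final} says that $x'=\psi(x)$. Since $J'(\Qp)$ acts freely on the geometric points of $\M'_\infty$, it follows that $\Lambda$ lies in the graph of $\psi:J\to J'$. Dividing $\Xt''\times_XX^u\to\M_\infty$ by $\Lambda\times K''$ gives the required map $X\to S_\psi$. This proves Theorem \ref{main}, granting the proposition.

\medskip

Proposition \ref{graph} concerns only $X_C$, so we may enlarge $E$ as in section \ref{sec2} for both data. The bundle $T$ on $X$ has two norms. By Proposition \ref{kob}, both are equivalent to $\kob_X$. Hence there is a constant $c$ with
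\begin{equation}\label{equiv}
c^{-1}|v|\le|v|'\le c|v|
\end{equation}
at all $C$-points, and by continuity at all points. Choose an $L$-frame and an $L'$-frame of $T$ at one rational point, and use them to identify $\fn$ with $\fn'$. Then $L$ and $L'$ are subgroups of $\GL(\fn)$.

\begin{lemma}\label{levi}
We have $L\subset L'$, and every $L$-frame of $T$ is an $L'$-frame.
\end{lemma}

\begin{proof}
Let $W$ be a non-trivial irreducible representation of $L$ on which the cocharacter $\mu$ acts trivially. We first show that every bounded section $s$ of the associated analytic bundle on $X$ is zero.

There are a weight $\chi$ of $W$ and a root $\beta$ occurring in $\fn$ with $\langle\chi,\beta^\vee\rangle>0$. Indeed, suppose that all these numbers are $\le0$. In each simple factor of $G_1$, the sum of the $\beta^\vee$ is a positive multiple of the component of $\mu$. Since $\langle\chi,\mu\rangle=0$, all the numbers are then $0$. The $\beta^\vee$ span the coweight space, so $W$ is trivial, contrary to assumption.

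Let $\ell:\PP^1\to\F$ be the orbit of the base point under the subgroup ${\rm SL}_2$ attached to $\beta$. The bundle $\ell^*(G_1\times^PW)$ is the direct sum of the line bundles $\OO(-\langle\chi,\beta^\vee\rangle)$, for $\chi$ running over the weights of $W$ with multiplicity. Let $W^-\subsetneq W$ be the sum of the weight spaces with $\langle\chi,\beta^\vee\rangle\le0$. Let $\mathcal U\subset G_1(C)$ be the non-empty open set given by Proposition \ref{curves}(i). Take $g\in\mathcal U$ and $x\in\Xt(C)$ with $\pi(x)=gP$. By (C) and Lemma \ref{pot}(iv), applied above the curve $g\ell$, we have $g^{-1}s(x)\in W^-$. The same holds with $gl$ in place of $g$, for all $l\in L(C)$ close to $1$. These $l$ are Zariski dense in $L$, so $g^{-1}s(x)$ generates a subrepresentation contained in $W^-$. Thus $s(x)=0$. The images of these points $x$ form a non-empty open subset of $X(C)$, so $s=0$.

Now let $t\in\fn^{\otimes r}\otimes(\fn^\vee)^{\otimes r}$ be invariant under $L'$. It defines a section $t_X$ of $T^{\otimes r}\otimes(T^\vee)^{\otimes r}$ which is bounded for $|\ |'$, and so for $|\ |$ by \eqref{equiv}. Decompose the tensor space into irreducible representations of $L$. The components of $t_X$ in the non-trivial ones vanish by the above. The others are bounded functions, hence constant by Theorem \ref{liouville}. So $t_X$ is given in every $L$-frame by one and the same $L$-invariant tensor, which is $t$ by the choice of frames at the base point. Finally, $L'$ is reductive and contains the scalars, so it is the stabilizer in $\GL(\fn)$ of all such tensors $t$.
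\end{proof}

Identify $\fa$ with $\fa'$ by sending $\mu$ to $\mu'$. By the lemma, $P\subset P'$ inside $\GL(\fa)$. By (E), the $P$-torsor $\pi^*(G_1\to\F)$ is the set of isomorphisms of extensions $\fa\otimes\Oh\to\A$ whose restriction to $\fn$ is an $L$-frame. The same holds for the second datum, with the same $\A$. So the lemma gives a $P$-equivariant map $\pi^*G_1\to\pi'^*G'_1$. Let $P$ act on $\fg'_1$ through $P'$, and put $\W=G_1\times^P\fg'_1$, a homogeneous vector bundle on $\F$. We obtain a $K\times K'$-equivariant isomorphism on $\Xt$,
\[
\kappa:\pi^*\W\overset{\sim}{\longrightarrow}\pi'^*(G_1'\times^{P'}\fg'_1)=\fg'_1\otimes\Oh .
\]

\begin{lemma}\label{tempered}
In standard frames, $\kappa$ is bounded above each compact subset of $\F^a$.
\end{lemma}

\begin{proof}
We begin with an estimate. Let $H$ be a complete discretely valued field over $\Qp$ with perfect residue field, let $C_H$ be its completed algebraic closure, and let $n\ge1$. Then there is a constant $c(H,n)$ such that, for every extension $H'/H$ of degree at most $n$,
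\begin{equation}\label{tate}
|z|\le c(H,n)\sup_{\tau\in\Gal(\bar H/H')}|\tau z-z|\qquad\text{for all }z\in C_H(1).
\end{equation}
Indeed, by Tate's theorem \cite{T}, $C_H(m)$ has no continuous Galois cohomology in degrees $0$ and $1$ when $m\ne0$. By the open mapping theorem, an inequality of this form holds for $C_H(m)$ and the full group $\Gal(\bar H/H)$. Now let $m=[H':H]$, and suppose that $|\tau z-z|\le\delta|z|$ on $\Gal(\bar H/H')$, with $\delta<1$ and $z\neq 0$. The product $z_1\in C_H(m)$ of the translates of $z$ by a set of coset representatives satisfies $|\tau z_1-z_1|\le\delta|z_1|$ for all $\tau\in\Gal(\bar H/H)$. This bounds $\delta$ from below in terms of $H$ and $m$, and \eqref{tate} follows.

At a point $x$ of $\Xt$, let $\varphi$ and $\varphi'$ be standard frames of $\A_x$ for the two data. Then $\kappa$ is bounded in terms of the element $\varphi'^{-1}\varphi$ of $P'$. The restriction of this element to $\fn$, and the inverse of the restriction, are uniformly bounded by \eqref{equiv}. Since $P'$ is closed in $\GL(\fa)$, it remains to bound $|a|'$, where $a=\varphi(\mu)$.

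A compact subset of $\F^a$ is covered by finitely many sets $\pi(B_\infty)$, each contained in some $\F_i$, where $B$ is a connected open affinoid in $\M_{K_1}$ for an open subgroup $K_1\subset K$, and $B_\infty$ is its inverse image in $\M_\infty$. Fix $B$ and $i$, and use $g_i$ to define $\varphi$. For $j\in J(\Qp)$, pull $\Xt$ back along $B_\infty\xrightarrow{j}\M_\infty\to\Gamma\backslash\M_\infty$. The result is profinite \'etale over $B$, and on it $a$ is a function with values in $\fg'$. By Lemma \ref{pot}(i), it suffices to bound $|a|'$, independently of $j$, at the points $x$ above a Shilov point $\eta$ of $B$.

Embed $\HH(\eta)$ in a field $H$ as above, and regard $x$ as a $C_H$-valued point. Its image in $X$ is defined over an extension $H'/H$ of degree at most $n=\deg(X/S)$. The group $\Gal(\bar H/H')$ acts on $\A_x$, preserving both norms. Put $a_1=\varphi'(\mu')$. The elements $a$ and $a_1$ both lift $1$, and $|a|$ and $|a_1|'$ are uniformly bounded. So $\tau a-a$ and $\tau a_1-a_1$ lie in $T_x(1)$, and by \eqref{equiv} they are uniformly bounded for either norm. Translation by $j$ identifies $(T_x,|\ |)$ with the fixed normed space $(T_\eta\otimes C_H,|\ |)$. Apply \eqref{tate} to the coordinates of $a-a_1\in T_x(1)$ in a fixed basis of $T_\eta$. We find that $|a-a_1|$ is bounded independently of $j$ and $x$. By \eqref{equiv}, the same holds for $|a-a_1|'$, and so for $|a|'$.
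\end{proof}

\begin{lemma}\label{trivial}
The vector bundle $\W$ is trivial.
\end{lemma}

\begin{proof}
Let $\ell:\PP^1_C\to\F_C$ be a morphism, and write $\ell^*\W=\bigoplus\OO(m_i)$. Since $\W$ is homogeneous, we may assume by Proposition \ref{curves}(i) that $\ell$ factors through $\F^a$. The covering $\Xt\times_\F\PP^1_C$ is non-empty. On it, the restriction of $\kappa$ to $\OO(m_i)$ is a nowhere vanishing section of $\OO(-m_i)\otimes\fg'_1$, which is bounded by Lemma \ref{tempered}. Lemma \ref{pot}(iv) gives $m_i\le0$. On the other hand $\sum m_i=0$, because $G'_1$ acts on $\fg'_1$ with determinant $1$. So $\ell^*\W$ is trivial for every $\ell$. In characteristic zero, a vector bundle with this property on a rationally connected smooth projective variety is trivial, by Biswas and dos Santos \cite{BdS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graph}]
Let $W_0=H^0(\F,\W)$, a representation of $G_1$ over $E$. By Lemma \ref{trivial}, $\W=W_0\otimes\OO_\F$ equivariantly. So $\kappa$ is an equivariant element of $\Hom(W_0,\fg'_1)\otimes\Oh(\Xt)$, and it is tempered by Lemma \ref{tempered}. By Theorem \ref{liouville}, it is constant on $Y$. Its value is an isomorphism $W_0\otimes C\to\fg'_1\otimes C$ which commutes with $\Delta$, and hence with the Zariski closure $H\subset G\times G'$ of $\Delta$.

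The kernel of $H\to G$ is therefore a subgroup of $G'$, defined over $\Qp$, which acts trivially on $\fg'_1$. It also acts trivially on the Galois conjugates of $\fg'_1$, so it is trivial.

Write $H$ as the stabilizer of a line in a representation of $G\times G'$. This line defines a local subsystem on $X_C$, which is preserved by the geometric Sen operator. By (D), it follows that for every $x\in Y(C)$,
\begin{equation}\label{sen}
(\Lie H)_C\ \text{ contains the graph of the isomorphism }\ \fn_{\pi(x)}\simeq T_x(1)\simeq\fn'_{\pi'(x)}.
\end{equation}
The set $\pi(Y(C))=\F^a(C)$ is Zariski dense in $\F$, and the $\fn_y$ generate $\fg_1$. So the image of $\Lie H$ in $\fg$ contains $\fg_1$ after extension of scalars. Being defined over $\Qp$, it is all of $\fg$. Thus $H$ is the graph of a homomorphism $\alpha:G\to G'$.

Fix $x$, and put $y=\pi(x)$ and $y'=\pi'(x)$. By \eqref{sen}, $d\alpha$ maps $\fn_y$ isomorphically onto $\fn'_{y'}$. Every non-zero ideal of $\fg$ over $\Qp$ meets $\fn_y$ after extension to $C$, so $d\alpha$ is injective. Now work over $C$. The ideal $d\alpha^{-1}(\fg'_1)$ contains $\fn_y$, and hence $\fg_1$. Write $\fg'_1=d\alpha(\fg_1)\oplus R$ as a $\fg_1$-module. If $R\ne0$, then $R$ contains a non-zero vector killed by $\fn_y$. But the centralizer of $\fn'_{y'}$ in $\fg'_1$ is $\fn'_{y'}$ itself, which lies in $d\alpha(\fg_1)$. So $R=0$. The image of $d\alpha$ is defined over $\Qp$ and contains $\fg'_1$, so it is $\fg'$. As $G$ is adjoint, $\alpha$ is an isomorphism.
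\end{proof}

\begin{proof}[Proof of Corollary \ref{mostow}]
(i) Apply the above to $X=\Gamma^0\backslash\M^0$, choosing $X^u$ above $\M^0$. The maps from $X^u$ to $\M^0$ and to a component $\M'^0$ of $\M'_{K'}$ are Galois coverings, with groups $\Lambda\cap(1\times\Gamma')$ and $\Lambda\cap(\Gamma\times1)$. Both groups are trivial, since $\Lambda$ lies in the graph of $\psi$. So $\M^0\simeq X^u\simeq\M'^0$, and $\Lambda$ is identified with both stabilizers. The space $\Xt''\times_XX^u$ is then open and closed in $\M_\infty$ and in $\M'_\infty$, and the two embeddings differ by $\psi$. Thus the isomorphism is modular. We note that if $\psi$ lifts it on the component $Y_0$ of $\M_{\infty,C}$, then
\begin{equation}\label{stab}
\alpha\big({\rm Stab}_K(Y_0)\big)={\rm Stab}_{K'}(\psi Y_0).
\end{equation}

(ii) The first assertion is a special case of (i). The group $K$ permutes the components above $\M^0_C$ transitively. So, for a fixed $Y_0$, every automorphism is induced by some $\psi=(\alpha,j)$ with $\psi Y_0=Y_0$. By \eqref{stab}, $\alpha$ normalizes $\Delta_0={\rm Stab}_K(Y_0)$. This compact group is Zariski dense in $G$ by Proposition \ref{graph}, and so it is open. Its normalizer in $\Aut(G)(\Qp)$ is therefore compact, and contains $\Delta_0$ with finite index. If $\alpha$ is conjugation by an element of $\Delta_0$, then $\psi$ acts on $\M^0$ as an element of $J^0$.
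\end{proof}

\begin{proof}[Proof of Corollary \ref{RZ}]
By \cite[Theorem 5.1.2]{PR}, each connected component of a Rapoport--Zink space maps isomorphically onto one for the adjoint datum. Factors on which $\mu$ is trivial contribute only copies of ${\rm Spf}\,O_E$. So we may assume that both data are reduced. By \cite[Theorem 1.2]{GLX}, the components of $\N$ are distinguished by the Kottwitz homomorphism, so $J(\Qp)$ permutes them transitively. This gives the ``if'' part.

Conversely, an isomorphism of components induces one of generic fibers. After enlarging $E$, Corollary \ref{mostow} gives an isomorphism of data $\psi=(\alpha,j)$ satisfying \eqref{stab}. Let $G_i$ be a $\Qp$-simple factor of $G$. If $G_i$ is anisotropic, its building is a point and there is nothing to check. Otherwise $G_i^{\rm sc}(\Qp)$ acts trivially on $\pi_0(\M_{\infty,C})$, by \cite[Theorem 1.14]{GLX} applied to the basic, hence Hodge--Newton irreducible, datum for $G_i$. So the inverse image of ${\rm Stab}_K(Y_0)$ in $G_i^{\rm sc}(\Qp)$ is the inverse image of $K$. This is the parahoric subgroup of $G_i^{\rm sc}(\Qp)$ attached to the facet, and it determines the facet. The same holds for the second datum, so \eqref{stab} shows that $\alpha$ matches the facets.
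\end{proof}

\section{Proofs of Propositions \ref{curves} and \ref{kob}}\label{sec5}

\subsection{Projective curves}

For an extension $D_2/D_1$ of valued fields, let $t(D_2/D_1)$ be the transcendence degree of the residue field extension. It is additive in towers. For a point $z$ of an $n$-dimensional variety or rigid space over $D$, we have $t(\HH(z)/D)\le n$. Equality holds at some point of any non-empty variety, and such a point lies above a generic point.

\begin{lemma}\label{codim}
Assume that the datum is isotropic. If $z$ is a point of $\F_D$ outside $\F^a_D$, then $t(\HH(z)/D)\le d-2$.
\end{lemma}

\begin{proof}
The modification of $\E_1$ at $z$ is $\E_{b_1}$, for a non-basic class $b_1$ with the same Kottwitz invariant as $b$. Let $\nu$ be its dominant Newton point, and put $r=\langle2\rho,\nu\rangle>0$.

We first show that $r\ge2$. Under the bijection $B(G)\simeq B(J)$, the class $b_1$ corresponds to a class with Newton point $\nu$ and trivial Kottwitz invariant. By He's theorem \cite{H1,H2}, this class is represented by a $\sigma$-straight element $w$ of the Iwahori--Weyl group of $J$ over $\Qb$, whose length is $r$. As the Kottwitz invariant is trivial, we may assume that $w$ lies in the affine Weyl group, after $\sigma$-conjugating by an element of length zero. If $r=1$, then $w$ is a simple reflection in one $\Qp$-simple factor. The number of $\sigma$-orbits on the affine Dynkin diagram of this factor is one more than its $\Qp$-rank, so it is at least two. Also $\sigma$ permutes the connected components of the diagram transitively. Hence the orbit of $w$ contains no connected component, and generates a finite group. This forces $\nu=0$, a contradiction.

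It remains to prove that $t(\HH(z)/D)\le d-r$. This is the dimension bound for Newton strata of \cite{CS,CFS}; we give the argument, since we need it over every $D$. Let $D_1$ be the completed algebraic closure of $\HH(z)$. Consider the infinite level local Shimura variety of $(G,b_1,\mu)$. The fiber of its Hodge--Tate period map above $z\in\F(D_1)$ is isomorphic to the group sheaf $\Aut(\E_{b_1})$. By \cite[III.5.1]{FS}, this has a subgroup $U$ which is a successive extension of Banach--Colmez spaces of positive slopes, of total dimension $r$. The Banach--Colmez space of slope $m/n$ is an extension of $B^+_\dR/\xi^m$ by $\mathbb Q_{p^n}$. So $U$ has a filtration in which $r$ of the successive quotients are $\mathbb G_a$ and the others are locally profinite. The quotient maps are surjective on geometric points.

Take the Gauss point of the first $\mathbb G_a$, and lift it to a point $u_1$ of $U$ over the completed algebraic closure of its residue field. Over this new field, do the same for the second $\mathbb G_a$, and so on. We get a point $u=u_1\cdots u_r\in U(D_2)$ with $t(D_2/D_1)=r$. By induction, $u$ is defined over no proper complete algebraically closed subfield of $D_2$ containing $D_1$. But $u$ is defined over the completed algebraic closure of the residue field of its image at finite level, and this field contains $D_1$. That image is a point of a rigid space of dimension $d$ over $D$. Hence $t(\HH(z)/D)+r=t(D_2/D)\le d$.
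\end{proof}

\begin{proof}[Proof of Proposition \ref{curves}]
Let $B$ be an irreducible variety of dimension $m$ over $D$, and let $\mathcal Z\to B$ be a proper map. Suppose given a map $\mathcal Z\to\F_D$ whose fibers above points outside $\F^a$ have dimension at most $m-d+1$. Let $\eta$ be a point of $B$ with $t(\HH(\eta)/D)=m$. Then $\mathcal Z_\eta$ maps into $\F^a$. For if a point $w$ above $\eta$ did not, Lemma \ref{codim} would give
\[
m\le t(\HH(w)/D)\le(d-2)+(m-d+1)<m .
\]

For (i), take $D=C$, $B=G_1$ and $\mathcal Z=G_1\times\PP^1$, mapping to $\F$ by $(g,z)\mapsto g\ell(z)$. The condition on the fibers holds by homogeneity. The set of points of $B$ whose fiber maps into $\F^a$ is open, by properness. It is non-empty, so it contains $C$-points.

For (ii), embed $\F$ in a projective space. Let $B$ be the space of $(d-1)$-tuples of cubic forms vanishing at the two given points, and let $\mathcal Z\subset B\times\F$ be the family of their common zero loci. Any other point of $\F$ imposes $d-1$ independent conditions, so the condition on the fibers holds. The cubics define an embedding of the complement of the two points. By Bertini's theorem, $\mathcal Z_\eta$ is a geometrically irreducible curve through both points. Take its normalization over the completed algebraic closure of $\HH(\eta)$.
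\end{proof}

\subsection{Discs}

We use the following result of Dwork and Robba \cite{DR}, cf.\ \cite[Theorem 2.1]{Lu}. For each $n$ there is $r(n)>0$ such that every finite \'etale cover of $\mathbb D$ of degree at most $n$ splits completely over the disc of radius $r(n)$ around $0$.

\begin{proof}[Proof of Proposition \ref{kob}]
We first prove $|v|\le c\kob_X(v)$. By Faltings' local correspondence \cite[Theorem 3]{Fa}, there are constants $N$ and $c_0$ with the following property. If a $\mathbb Z_p$-local system on the circle $\{|u|=1\}$ over $C$ is constant modulo $p^N$, then $\theta(u\partial_u)$ has norm at most $c_0$. Indeed, $\theta(u\partial_u)$ is the logarithm of the matrix, close to $1$, by which a generator of $\mathbb Z_p(1)$ acts in a suitable integral basis on the tower of $p$-power roots of $u$.

Let $f:\mathbb D\to X_C$, and pull back the local system given by the lattice in $\fg$. It is constant modulo $p^N$ on a disc $\{|t|\le|a|\}$, where $a\in C^\times$ is independent of $f$. This disc contains the circle with coordinate $u=(t-a)/a$, which passes through $t=0$. So $|\theta(\partial_t)|\le c_0/|a|$ at $0$. By (D), this operator is $\pm{\rm ad}(f'(0))$. Since ${\rm ad}$ is injective on $\fg$, the norm $|f'(0)|$ is bounded independently of $f$.

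For the other inequality we must construct discs. By the splitting result above, it is enough to do so in $\M_K$. Fix a basis $N_1,\dots,N_d$ of $\fn^-$. Finitely many translates $w\exp(\sum t_iN_i)P$ of the unit polydisc in the big cell cover $\F$, where $w\in G_1(E)$. Let $Q$ be the disjoint union of the corresponding perfectoid polydiscs over $C$, with coordinates $t_i^{1/p^\infty}$. On $Q$ we have the element
\[
g=w\exp\Big(\sum[t_i^\flat]N_i\Big)\in G_1(B^+_\dR(Q)).
\]
Let $\fn(\epsilon)$ be the closed ball of radius $\epsilon\in|C^\times|$ in $\fn_C$. Consider the map to the $B^+_\dR$-Grassmannian
\begin{equation}\label{chart}
Q\times\fn(1)\longrightarrow{\rm Gr}_G,\qquad(q,V)\longmapsto g(q)\exp(\xi^{-1}\tilde V)\,G(B^+_\dR),
\end{equation}
where $\tilde V\in\fn\otimes B^+_\dR$ is any lift of $V$. It defines a family of modifications of $\E_1$, which is the trivial modification on $Q\times\{0\}$. The space of $K$-level structures on this family is \'etale over $Q\times\fn(1)$, cf.\ \cite[III.2.4]{FS}, and has a tautological section over $Q\times\{0\}$. The latter is the limit of the spatial diamonds $Q\times\fn(\epsilon)$. By \cite[Proposition 11.23]{S2}, the section extends to $Q\times\fn(\epsilon)$ for some $\epsilon>0$.

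Now let $x\in\M_\infty(C)$. Choose $q\in Q(C)$ above $\pi(x)$, and write $\gamma_x=g(q)\mu(\xi)^{-1}h$ as in \eqref{gamma}. The modification of $\E_b$ at the point $\bar h^{-1}\exp(V)P^-$ is given by the lattice $h^{-1}\exp(\tilde V)\mu(\xi)G(B^+_\dR)$. The element $\gamma_x$ carries this lattice to
\[
g(q)\,\mu(\xi)^{-1}\exp(\tilde V)\,\mu(\xi)\,G(B^+_\dR)=g(q)\exp(\xi^{-1}\tilde V)\,G(B^+_\dR).
\]
So these modifications of $\E_b$ form the family \eqref{chart} at $q$, and they have a $K$-level structure for $V\in\fn(\epsilon)$. By (A), we obtain a map $\fn(\epsilon)\to\M_{K,C}$ which sends $0$ to the image of $x$. Its differential at $0$ is the frame $\Ad(\bar h^{-1})$, which corresponds under \eqref{KS} to $\Ad(\bar g(q))$. The elements $\bar g(q)$ lie in a bounded subset of $G_1(C)$, and $\epsilon$ is independent of $x$. Restricting to lines in $\fn(\epsilon)$ gives $\kob(v)\le c|v|$.
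\end{proof}

\section{Concluding remarks}

\noindent a) The hypothesis on the datum cannot be dropped. The Lubin--Tate spaces are basic with $J$ anisotropic, and their components are open balls. The same happens in case a) of \cite[\S5]{KR}, where the hermitian space is anisotropic and the moduli space is a formal disc. The deformation space of an ordinary elliptic curve is a non-basic example. In all these cases there are non-constant bounded functions and non-modular automorphisms. We have not classified the isomorphisms between two spaces neither of which is isotropic. The isotropy of $J$ enters our proof only through the inequality $r\ge2$ in Lemma \ref{codim}.

\smallskip

\noindent b) By the uniformization theorem \cite[Theorem 6.30]{RZ}, the tube over the basic locus of a PEL Shimura variety of sufficiently small level is a finite union of quotients of a local Shimura variety by arithmetic groups. Suppose that the adjoint local datum is reduced and isotropic. Theorem \ref{main} then shows that a single component of this tube, as an abstract rigid space over $E$, determines the adjoint local datum and the commensurability class of the uniformizing group.

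\smallskip

\noindent c) We have used in two places that the correspondence is defined over a discretely valued field: in the proof of Theorem \ref{liouville}, and in the construction of $\A$ and the estimate of Lemma \ref{tempered}. The results of \cite{B,A} for Drinfeld spaces are not subject to this restriction. We do not know whether Theorem \ref{main} holds for correspondences defined only over $C$.

\end{document}
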